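\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\imu}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\bn}{\mathbf n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sR}{\mathsf R}
\newcommand{\ve}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf $\bullet$ #1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Stable Langmuir collapse for the deterministic and stochastic Zakharov system}
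\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the formation of singularities for the Zakharov system in three dimensions. First, we prove that supersonic Langmuir collapse is stable without any symmetry: an open set of data in $H^6\times H^5\times H^4$ blows up in finite time, at the scale $(T-t)^{2/3}$, and stays close to the first Zakharov--Shur profile. Second, this collapse survives conservative noise. Third, if the noise is non-degenerate, every smooth datum with nonzero Schr\"odinger component collapses with positive probability in any prescribed time. The main step is mode stability in all spherical harmonics. It rests on a positivity property of the linearized operator and requires no numerical computation of the profile or of the spectrum.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

We consider on $\R^3$ the stochastic Zakharov system
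\begin{equation}\label{SZ}
\left\{\begin{aligned}
\imu\dd X+\Delta X\dd t&=\Re(Y)X\dd t+\imu X\circ\mathrm dW_1,\\
\imu\dd Y+|\nabla|Y\dd t&=-|\nabla||X|^2\dd t+\mathrm dW_2 .
\end{aligned}\right.
\end{equation}
Here $W_j=\imu B_j$ and $B_j=\sum_k\phi_k^{(j)}\beta_k^{(j)}$, with independent real Brownian motions $\beta_k^{(j)}$, and $\circ$ is the Stratonovich product. Without noise, $u=X$ and $n=\Re Y$ solve Zakharov's equations \cite{Z}
\begin{equation}\label{Z}
\imu\partial_tu+\Delta u=nu,\qquad \partial_t^2n-\Delta n=\Delta|u|^2 .
\end{equation}
These equations were introduced to describe the collapse of Langmuir waves. Collapse is physically relevant only if it persists under perturbations, and perturbations have no symmetry.

Herr, R\"ockner, Spitz and Zhang \cite{HRSZ3,HRSZ4} constructed maximal solutions of \eqref{SZ} in dimensions three and four and proved blow-up alternatives. They also showed that strong non-conservative noise suppresses singularities. Their results leave open whether a solution driven by conservative noise can blow up. The underlying deterministic question, whether an open set of data blows up, has also been open in these dimensions. We answer both questions in dimension three.

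Let $D=y\cdot\nabla$. The profile of the collapse is a radial solution of
\begin{equation}\label{prof}
\Delta P=(\omega+N_*)P,\qquad (D+2)(D+\tfrac72)N_*=A\Delta P^2,\qquad P(0)=1,\quad\omega=\tfrac67A-3,
\end{equation}
with $P$ positive and decreasing. It is constructed in Proposition \ref{P:prof}, with $17/4\le A\le22/5$. Put $N_*^1=(D+2)N_*$. Given $b>0$, $T>0$ and $x_0\in\R^3$, we write $\lambda(t)=(\frac32b(T-t))^{2/3}$ and
\begin{equation}\label{ss}
U=\frac{\lambda^{3/2}}{b\sqrt A}\,u(t,x_0+\lambda y),\qquad N=\lambda^2n(t,x_0+\lambda y),\qquad N_1=\frac{\lambda^{7/2}}b\,\partial_tn(t,x_0+\lambda y).
\end{equation}
The parameter $b$ fixes the collapsing mass $Ab^2\|P\|_{L^2}^2$. We allow a time-independent background field $u_\flat$, and $U_\flat$ denotes its rescaling as in \eqref{ss}.

\begin{theorem}[Stable collapse]\label{T1}
For every small $\delta>0$ there is $\delta_0>0$ with the following property. Let $b>0$ and $u_\flat\in H^8$, and let $\lambda_0>0$ be sufficiently small in terms of $\delta,b,u_\flat$. Suppose that the data $(u_0,n_0,n_1)$ of \eqref{Z} satisfy
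\begin{equation}\label{data}
\Big\|\frac{\lambda_0^{3/2}}{b\sqrt A}(u_0-u_\flat)(\lambda_0\cdot)-P\Big\|_{H^6}+\|\lambda_0^2n_0(\lambda_0\cdot)-N_*\|_{H^5}+\Big\|\frac{\lambda_0^{7/2}}bn_1(\lambda_0\cdot)-N_*^1\Big\|_{H^4}<\delta_0 .
\end{equation}
Then the maximal existence time $T$ is finite, with $T\le\lambda_0^{3/2}/b$. There are $x_0\in\R^3$ and a real function $\gamma(t)$ such that
\begin{equation}\label{concl}
\|e^{-\imu\gamma}(U-U_\flat)-P\|_{H^6}+\|N-N_*\|_{H^4}+\|N_1-N_*^1\|_{H^4}\le\delta\qquad\text{for all }0\le t<T .
\end{equation}
In particular, as $t\uparrow T$,
\begin{equation}\label{rates}
\|\nabla u(t)\|_{L^2}\sim(T-t)^{-2/3},\qquad\|u(t)\|_{L^\infty}\sim(T-t)^{-1},\qquad\|n(t)\|_{L^2}\sim(T-t)^{-1/3}.
\end{equation}
\end{theorem}

Condition \eqref{data} defines a nonempty open subset of $H^6\times H^5\times H^4$. The proof also covers derivative perturbations that are merely continuous in time.

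\begin{theorem}[Lower order perturbations]\label{T2}
Let $\cE(t)=\imu(\mathbf a\cdot\nabla+\nabla\cdot\mathbf a)+c$, where $\mathbf a$ and $c$ are real and continuous in $t$ with values in every $W^{m,\infty}$. Theorem \ref{T1} remains true for
\begin{equation}\label{PZ}
\imu\partial_tu+\Delta u=nu+\cE u,\qquad\partial_t^2n-\Delta n=\Delta|u|^2,
\end{equation}
provided that $\|\mathbf a(t)\|_{W^{7,\infty}}+\|c(t)\|_{W^{6,\infty}}\le\delta_0$ for $0\le t\le\lambda_0^{3/2}/b$.
\end{theorem}

\noindent{\bf Hypothesis (H).} The $\phi_k^{(j)}$ are real-valued, and $\sum_k\|\phi_k^{(j)}\|_{H^m}^2<\infty$ for all $m$ and $j=1,2$.

\smallskip
The noise is called \emph{non-degenerate} if each of the two families spans a dense subspace of every $H^m(\R^3;\R)$. A solution of \eqref{SZ} \emph{collapses} if its maximal existence time $T$ is finite and $(X,\Re Y)$ satisfies \eqref{rates}.

\begin{theorem}[Collapse in the presence of noise]\label{T3}
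Assume (H).
\begin{enumerate}
\item[(i)] Fix $\delta,b,u_\flat$ as in Theorem \ref{T1}. Let $(X_0,Y_0)\in H^6\times H^5$ be such that $(X_0,\Re Y_0,-|\nabla|\Im Y_0)$ satisfies \eqref{data}. Then the probability of collapse tends to one as $\lambda_0\to0$, uniformly in such data.
\item[(ii)] Let the noise be non-degenerate. For all $X_0,Y_0\in H^\infty$ with $X_0\ne0$ and every $t_*>0$, the solution collapses before time $t_*$ with positive probability.
\end{enumerate}
\end{theorem}

\begin{remark}
$(i)$ The data in Theorem \ref{T3}(ii) may be arbitrarily small. Thus no condition below the ground state gives almost sure global existence for such noise.

$(ii)$ The stability in \eqref{concl} is orbital and holds in a smooth topology. We claim neither convergence to the profile nor stability in the energy space.

$(iii)$ We do not treat dimension four. There the supersonic scale is $(T-t)^{1/2}$, and the ratio of the Schr\"odinger time $\lambda^2$ to $T-t$ does not decay. Its decay is essential in Section \ref{S:nl}.
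\end{remark}

\subsection{Background and motivation}

\subsubsection{Deterministic collapse}
Zakharov and Shur \cite{ZS} found a sequence of supersonic profiles, and Masselin \cite{Ma} proved their existence. Their point spectrum was discussed in the physics literature \cite{MK}. In the simulations of Landman, Papanicolaou, Sulem, Sulem and Wang \cite{LPSSW}, anisotropic data approach the first profile. Merle \cite{Me} proved that radial solutions of negative energy blow up in finite or infinite time.

Finite time blow-up in dimension three was established only recently. Yin \cite{Yin} constructed particular radial solutions asymptotic to each profile, and posed their stability as a problem \cite[Remark 1.3]{Yin}; see also \cite{CCS}. Liu \cite{Liu} proved finite time blow-up for all radial data of negative energy, by a virial argument that relies on radial symmetry and does not identify a profile. In dimension two, Ghoul, Liu and Masmoudi \cite{GLM} proved non-radial asymptotic stability of the Glangetas--Merle solutions \cite{GM} that bifurcate from the NLS ground state. No such bifurcation parameter is available for \eqref{prof}. In dimension four, Krieger and Schmid \cite{KS} constructed type II blow-up, and Candy and Nakanishi \cite{CN} proved scattering below the ground state. To our knowledge, Theorem \ref{T1} gives the first open set of blow-up data without symmetry in a dimension $d\ge3$.

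\subsubsection{Noise and blow-up}
Regularization by non-conservative noise is proved in \cite{HRSZ3,HRSZ4,SZZ}. For supercritical NLS, de Bouard and Debussche \cite{DD} showed that non-degenerate conservative noise produces blow-up with positive probability. They combined a control argument with the variance identity. For the Zakharov system there is no variance argument of this kind, and Theorem \ref{T2} takes its place.

\subsection{Novelties of the present work}

\subsubsection{Positivity}
Near collapse, $u$ follows the ground state of $-\Delta+n$, and the problem reduces to a nonlocal equation for $n$. We show that in each spherical harmonic of degree $\ell\ge1$ the linearized force is a positive operator in a suitable unknown. For $\ell\ge2$, the translation mode then provides an explicit strict supersolution.

\subsubsection{The sectors with symmetry modes}
For $\ell=0,1$ we subtract the symmetry mode so that the leading Taylor coefficient vanishes. The remaining equation is a contraction in a weighted supremum norm, uniformly in the closed right half-plane. This excludes Jordan blocks as well. The constants come from rational barriers, and the one-variable inequalities that are needed are all displayed.

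\subsubsection{The nonlinear argument}
We couple the linear theory to an adiabatic estimate without loss of derivatives. Several tools here are borrowed. The instantaneous ground state and reduced resolvent go back to Kato \cite{Ka} and are used for the Zakharov system in \cite{GLM}. Energies built from powers of the Schr\"odinger operator occur in \cite{Yin}. The splitting into a dissipative and a compact part, followed by a Brouwer argument, follows \cite{MRRS}. For Theorem \ref{T3} we use the rescaling transforms of \cite{HRSZ3,HRSZ4}, the strategy of \cite{DD}, and transport by gradient flows as in \cite{BP}.

\subsection{Notation}
We put
\[
r=|y|,\qquad s=r^2,\qquad z=\frac s{s+3},\qquad\rho=\frac r{\sqrt3},
\]
so that $D=r\partial_r=2z(1-z)\partial_z$ on radial functions. The \emph{core} is the region $s\le3$, that is $z\le\frac12$. The \emph{tail} is the region $s\ge3$. Inverses are taken from the origin:
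\[
(D+c)^{-1}f(r)=\int_0^1f(\sigma r)\sigma^{c-1}\dd\sigma .
\]
For real $c$ they preserve positivity and monotonicity. Moreover, $|(D+\mu+c)^{-1}f|\le(D+c)^{-1}|f|$ if $\Re\mu\ge0$.

We use the following comparison principle for sub- and supersolutions. Let $\mathcal V$ be a positive Volterra operator that contracts $\sup|f|/r^k$ near $r=0$. If $f=O(r^k)$ and $f\le\mathcal Vf$, then $f\le0$. In our applications the contraction follows from $2A<22$ or from a coefficient that vanishes at the origin. Decimals denote exact rational numbers, and coefficients in inequalities are rounded in the safe direction.

\medskip\noindent{\bf Organization.}
Section \ref{S:res} removes the noise, and Section \ref{S:prof} constructs the profile. Linear stability is proved in Section \ref{S:lin}. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S:nl}, and Theorem \ref{T3} in Section \ref{S:noise}. The appendices verify the barriers for $\ell=1$ and $\ell=0$.

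\section{Rescaling transforms and local theory}\label{S:res}

Put
\[
\mathcal T_t=\int_0^te^{\imu(t-t')|\nabla|}\dd B_2(t'),\qquad u=e^{-\imu B_1}X,\qquad v=Y-\mathcal T_t .
\]
By It\^o's formula, \eqref{SZ} is equivalent to the first equation of \eqref{PZ} with $n=\Re v$, coupled to $\imu\partial_tv+|\nabla|v=-|\nabla||u|^2$; see \cite[Section 3]{HRSZ3}. The coefficients are
\begin{equation}\label{coef}
\mathbf a=-\nabla B_1,\qquad c=|\nabla B_1|^2+\Re\mathcal T_t .
\end{equation}
Then $\partial_tn=-|\nabla|\Im v$, and the second equation of \eqref{PZ} holds. The transform can be restarted at any time, using the increments of the noise. An integration by parts in $\mathcal T_t$ shows that the coefficients depend continuously on the paths of $B_1$ and $B_2$, with a finite loss of derivatives.

\begin{lemma}\label{L:lwp}
For data in $H^6\times H^5\times H^4$, system \eqref{PZ} has a unique maximal solution that is continuous in this space. It extends as long as its norm is bounded. For data in $H^8\times H^7\times H^6$, existence on a compact interval persists under small changes of $\mathbf a,c$ in $C_tW^{9,\infty}$. The solution then depends continuously on them in $H^6\times H^5\times H^4$.
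\end{lemma}

\begin{proof}
Let $H=-\Delta+n$ and $m=2j\in\{6,8\}$. Then $\|H^ju\|_{L^2}+\|u\|_{L^2}$ is equivalent to $\|u\|_{H^m}$, with constants depending on $\|n\|_{H^{m-2}}$, and
\[
\imu\partial_t(H^ju)=(H+\cE)H^ju+\imu(\partial_tH^j)u+[H^j,\cE]u .
\]
The operator $H+\cE$ is symmetric. The last two terms are controlled in $L^2$ by the norm of $(u,n,\partial_tn)$ in $H^m\times H^{m-1}\times H^{m-2}$. Since $\Delta|u|^2\in H^{m-2}$, the wave energy inequality closes the estimate. For $m=8$, Moser's inequalities make it linear in the top norm once the norm with $m=6$ is bounded.

For two solutions, subtract the identities with $j=1$. This gives a Lipschitz bound in $H^2\times H^1\times L^2$, in terms of the data and the coefficients. The usual iteration of the two linear equations now yields existence and uniqueness. The last assertion follows by interpolation and a continuity argument.
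\end{proof}

\section{The profile}\label{S:prof}

Put $R=P^2$, $Z=A(D+\frac32)^{-1}(1-R)$ and $V=-N_*=(D+1)Z/s$. Then the second equation of \eqref{prof} holds. We define
\begin{gather*}
\xi=-\frac{DP}P,\qquad w=\frac\xi r,\qquad\theta=\frac\xi s,\qquad\eta=\frac{D\xi}\xi,\qquad Q=(D+3)^{-1}w^2,\qquad\Sigma=w^2+3Q,\\
\Gamma=-D(Z/s),\qquad\Gamma_1=(D+2)\Gamma,\qquad\Gamma_2=(D+\tfrac72)\Gamma_1 .
\end{gather*}
The first equation of \eqref{prof} becomes
\begin{equation}\label{ric}
(D+1)\xi=\xi^2+s(V-\omega),\qquad\text{where}\quad sV=A(1-R)-Z/2 .
\end{equation}
Equivalently, $\theta=Z/s+Q-\omega/3$. Differentiation gives
\begin{equation}\label{ids}
-D\theta=\Gamma-w^2+3Q,\qquad-DV=\Gamma_1+\Gamma,\qquad\Gamma_2=-2AD(R\theta)=2AR(\Gamma+\Sigma).
\end{equation}
Since $\theta(0)=1$, the value of $\Gamma/s$ at the origin is $a_*=\frac{16A}{5(22-2A)}$, and $a_*>1$ for $A\ge17/4$. We write
\[
\Gamma=a_*sg,\qquad\Gamma_1=4a_*sj,
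\]
so that $g(0)=j(0)=1$. Finally, let
\[
\theta_+=1-0.9z+0.2z^2,\qquad R_-=(1-z)^3-z^2(0.15-0.05z-0.18z^2).
\]

\begin{proposition}\label{P:prof}
For some $A\in[\frac{17}4,\frac{22}5]$, system \eqref{prof} has a smooth radial solution with $P>0>P'$ for $r>0$. All derivatives of $P$ decay exponentially, and $|\nabla^kN_*|\lesssim\langle y\rangle^{-2-k}$. Moreover:
\begin{enumerate}
\item[(a)] The function $w-1/r$ increases to $\sqrt\omega$. We have $0<\eta<2$, $\eta\ge1-1/\xi$ and $\eta+2\xi>1$. In the core, $\eta\ge2-3z$.
\item[(b)] The functions $g$ and $j$ are positive and decreasing, and $j\le g$.
\item[(c)] Everywhere, $\xi\ge3z$ and $R\le(1-z)^3$. In the core,
\[
\theta\le\theta_+,\qquad R\ge R_-\ge(1-z)^2(1-z-0.15z^2-0.34z^3),\qquad s\Gamma\le10.02z^2-4.143z^3 .
\]
\item[(d)] In the tail,
\[
0.8r+0.9-\frac{1.3}r\le\xi\le0.6s,\qquad R\ge0.105e^{-0.6(s-3)},\qquad(D+\tfrac72)\Gamma\le0.492A .
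\]
\end{enumerate}
\end{proposition}

\begin{proof}
With $R=\exp(-2D^{-1}\xi)$, equation \eqref{ric} reads
\[
\xi=\mathcal F_A(\xi):=s+(D+1)^{-1}\xi^2-A(D+\tfrac32)^{-1}(R-1+s).
\]
As $2A<22$, this is a contraction on analytic functions $s+O(s^2)$ near the origin. The solution depends continuously on $A$. We continue it up to the first positive zero $r_*\le\infty$ of $PP'$. The map $\mathcal F_A$ is increasing in $\xi\ge0$. If $\xi\le s$, then $\mathcal F_A(\xi)$ is decreasing in $A$.

\step{Barriers.}
Let $\theta_b=1-z+d$, $R_b=\exp(-2D^{-1}(s\theta_b))$ and $Z_b=A(\frac67z-\frac{18}{77}z^2+\zeta)$. Put
\[
\cR=s\theta_b^2-\omega+(D+3)(Z_b/s-\theta_b).
\]
If $\cR\ge0$ and $(D+\frac32)Z_b\le A(1-R_b)$, then $s\theta_b$ is a subsolution. The reverse inequalities give a supersolution. We compute
\begin{gather*}
(D+\tfrac32)Z_b/A=1-(1-z)^3-\tfrac5{77}z^3+(D+\tfrac32)\zeta,\\
\cR=(8-\tfrac{20}{11}A)z+(\tfrac{14}{11}A-5)z^2-\tfrac{24}{77}Az^3+(6z-D-3)d+sd^2+\tfrac A3(D+3)\frac{(1-z)\zeta}z .
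\end{gather*}
We use four choices.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c|l}
&A&d&\zeta&\text{range}&\text{residual}\\\hline
1&\frac{17}4&\frac3{55}z+\frac1{10}z^2&0&z<1&(1-z)\cR/z^2\ge0.145-0.462z+0.357z^2+0.03z^3>0\\
2&\frac{22}5&\frac3{35}z^2(1-2z)&0&z\le\frac12&\cR\ge\frac{36}{35}z^3(1-2z)\ge0\\
3&\frac{17}4&\frac1{10}z+\frac15z^2&\frac3{110}z^2+\frac1{60}z^3&z\le\frac12&\cR/z\le-0.034-0.373z+0.763z^2+0.142z^3<0\\
4&\frac{22}5&\frac1{14}z^2(2-z)&\frac3{88}z^3&z\le\frac34&\cR/z^2\le-0.05+0.05z-0.557z^2+0.25z^3<0
\end{array}
\]
Rows 1 and 2 are subsolutions, because $d\ge0$ gives $R_b\le(1-z)^3$.

In row 3 we have $\theta_b=\theta_+$ and $R_b\ge R_-$, since
\[
3\theta_+R_-+(1-z)^2\partial_zR_-=z^3(-0.225+0.525z-0.336z^2+0.108z^3)\le0 .
\]
Also $(D+\frac32)\zeta=0.15z^2+\frac7{440}z^3-0.1z^4\ge\frac5{77}z^3+(1-z)^3-R_-$.

In row 4 we have $R_b\ge(1-z)^3-z^3(1-z)/7$, and $\frac3{88}(7.5-6z)\ge\frac5{77}+\frac17(1-z)$. So rows 3 and 4 are supersolutions.

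Consequently, for every $A\in[\frac{17}4,\frac{22}5]$, the following bounds hold in the core as long as $r<r_*$:
\begin{equation}\label{corebd}
1-z\le\theta\le\theta_+,\qquad R_-\le R\le(1-z)^3,\qquad0\le\frac ZA-\frac67z+\frac{18}{77}z^2\le\frac3{110}z^2+\frac1{60}z^3 .
\end{equation}
At $s=3$ they give $1.5\le\xi\le1.8$, $R\ge0.105$ and $Z\ge0.37A$. Since $s\Gamma=\frac72Z-A(1-R)$, they also give the bound on $s\Gamma$ in (c). The second inequality for $R_-$ in (c) reduces to $z(1-2z)(0.09-0.17z)\ge0$.

\step{Shooting.}
By \eqref{ids} and comparison, $\Gamma,\Gamma_1>0$, so $V$ is strictly decreasing on $(0,r_*)$. If $P'(r_*)=0$, then $(r^2P')'=s(\omega-V)P$ forces $V(r_*)<\omega$, and the zero is simple. Zeros of $P$ are simple as well. Hence the sets $\{A:P(r_*)=0\}$ and $\{A:P'(r_*)=0\}$ are open and disjoint.

Row 1 shows that $17/4$ is not in the second set. Let $A=22/5$, and note that $\varpi=w-1/r$ solves $\varpi'=\varpi^2+V-\omega$. Row 4 bounds $\xi$ on $r\le3$ and gives $\varpi(3)\le0.57$. For $3\le r<r_*$ we have $V\le(A-Z/2)/9\le0.4$, so $\omega-V>0.57^2$. Thus $\varpi$ remains below $0.57$, and $22/5$ is not in the first set. By connectedness, $r_*=\infty$ for some $A$, which we now fix.

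\step{Monotonicity.}
The function $V$ decreases to $0$, and $\varpi''=2\varpi\varpi'+V'$. If $\varpi'\le0$ at some point, then $\varpi$ decreases from there on. As $\varpi>-1/r$, its limit is $\sqrt\omega$. But then $\varpi>\sqrt\omega$, which implies $\varpi'>0$. Hence $\varpi$ increases, and its limit is $\sqrt\omega$. This gives $\eta\ge1-1/\xi$ and, together with the equations, the decay statements.

In the core, \eqref{ric} and \eqref{corebd} give
\[
(1+\eta)\theta\ge3-5.03z+2.7z^2-1.46z^3\ge3(1-z)\theta_+ .
\]
So $\eta\ge2-3z$ there. In the tail $\xi>1$, because $\varpi>0$. Thus $\eta>0$ and $\eta+2\xi>1$ everywhere, and $\xi$ is increasing.

The first identity in \eqref{ids} gives $\eta<2+\xi$, so $R\theta^2$ decreases. Since $R(r)/R(\sigma r)$ decreases for $\sigma<1$, so does $R\Sigma/s$. The last identity in \eqref{ids} becomes
\begin{equation}\label{geq}
(D+4)(D+\tfrac{11}2)g=4(D+\tfrac{11}2)j=R\Big(2Ag+(22-2A)\frac{5\Sigma}{8s}\Big).
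\end{equation}
Its Neumann series shows that $g$ and $j$ are strictly decreasing. Hence $g=4(D+4)^{-1}j\ge j$, and (b) holds.

The function $\chi=-D\theta$ is positive for small $r>0$, and it satisfies
\[
(D+3-2\xi)\chi=s\big[(\Gamma_1+\Gamma)/s-2\theta^2\big].
\]
At a first zero of $\chi$ the bracket is nonpositive, and it decreases as long as $\chi\le0$. So $\chi$ would remain negative, which contradicts $\theta\to0$. Thus $\theta$ decreases and $\eta<2$.

\step{The tail.}
Monotonicity gives $\theta\le0.6$, hence the lower bound for $R$. It also gives $\xi\ge1.5$ and $R\le\rho^{-3}/8$. Therefore $Z/A\ge\frac23+\frac1{12}\rho^{-3}-0.38\rho^{-3/2}$, and
\[
0.24-\frac Z{2A}\le0.19\rho^{-3/2}-\frac{\rho^{-3}}{24}-\frac7{75}\le\frac{0.055}{3.6}(6.6-s)_+\le R .
\]
The middle inequality holds because its left side is convex and decreasing in $s$. We conclude that $sV\le0.76A$.

For $\xi_-=0.8r+0.9-1.3/r$ and $r\ge\sqrt3$ we obtain
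\[
\xi_-^2-\xi_--D\xi_-=0.64s-0.16r-2.17-\frac{2.34}r+\frac{1.69}s\le0.64s-3.23\le s(\omega-V).
\]
Thus $D(\xi_--\xi)\ge(\xi_-+\xi-1)(\xi_--\xi)$. If $\xi_--\xi$ were positive somewhere, it would grow at least like $r^2$. This is impossible, so $\xi\ge\xi_-$. As $\xi_-\ge3z$ in the tail, (c) follows. Finally,
\[
(D+\tfrac72)\Gamma=\frac{2A(1-R-\xi R)}s\le\frac{2A}s\big(1-0.2625(1-0.6(s-3))\big)\le0.492A.\qedhere
\]
\end{proof}

\begin{remark}
In the normalization of \cite{Ma,Yin} the profile is $\frac23\sqrt A\,P(\cdot/\sqrt\omega)$, whose central value lies in $[1.37,1.40]$. Since $\mathcal F_A(\xi)$ decreases and $\lim w=\sqrt\omega$ increases with $A$, no other $A\in(\frac72,11)$ gives a positive decreasing solution. So $P$ is the first profile of those papers. We do not use this fact.
\end{remark}

\section{Linear stability}\label{S:lin}

Let $\langle\cdot\rangle$ be the average with respect to $R\dd y$. The function $P$ is the ground state of $-\Delta+N_*$. A perturbation $n$ of the potential changes it, at fixed $L^2$-norm and to first order, by $Pf$, where
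\begin{equation}\label{feq}
\Delta f-2w\partial_rf=n-\langle n\rangle,\qquad\langle f\rangle=0 .
\end{equation}
Put $\cK n=2A\Delta(Rf)$. Then $\cK=2AR+\cK'$, where $\cK':H^k\to H^{k+1}$ is bounded and is compact on $H^k$. On $\cH^k=H^k\times H^k$ we consider
\[
\cL(n,n')=\big(n'-(D+2)n,\ \cK n-(D+\tfrac72)n'\big).
\]
Shifting the blow-up time and the blow-up point gives the eigenvectors
\[
e_0=\big(N_*^1,(D+\tfrac72)N_*^1\big),\quad\cL e_0=\tfrac32e_0,\qquad\qquad e_i=\partial_i(N_*,N_*^1),\quad\cL e_i=e_i\quad(i=1,2,3).
\]
Let $E$ be their span.

\begin{theorem}[Linear stability]\label{T:lin}
There is a bounded projection $\Pi$ of $\cH^3$ onto $E$ that commutes with $e^{\tau\cL}$ and satisfies $\|e^{\tau\cL}(1-\Pi)\|\le Ce^{-c\tau}$ for some $c>0$.
\end{theorem}

\subsection{Reduction to an eigenvalue problem}
For $k\ge3$, use the squared norm $2A\|\nabla^kn\|_2^2+\|\nabla^kn'\|_2^2+\|n\|_2^2+\|n'\|_2^2$. At order $k$, the dilation terms give damping at rate at least $k+\frac12$, while the coupling costs at most $\sqrt{2A}<3$. At order zero, the form $-\frac12\|n\|_2^2+\|n\|_2\|n'\|_2-2\|n'\|_2^2$ is negative definite. The remaining terms are compact.

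Thus $\cL$ is a compact perturbation of the generator of an exponentially stable semigroup, and $e^{\tau\cL}$ is quasi-compact \cite[Chapter V]{EN}. Its spectrum in $\Re\mu\ge0$ consists of finitely many eigenvalues of finite multiplicity, and it decays exponentially on the complementary spectral subspace. The spectral projections for different $k$ agree on a dense set and have finite rank. So their common range consists of $H^\infty$ functions.

It therefore suffices to prove the following statement: if $\bn=(n,n')\in H^\infty\times H^\infty$, $\Re\mu\ge0$ and $(\cL-\mu)\bn\in E$, then $\bn\in E$. We may assume that $n=n(r)\mathcal Y$ for a spherical harmonic $\mathcal Y$ of degree $\ell$. Eliminating $n'$ gives
\begin{equation}\label{eig}
(D+\mu+2)(D+\mu+\tfrac72)n=\cK n+\beta(2D+\mu+\mu_e+\tfrac{11}2)n_e .
\end{equation}
Here $\beta\in\mathbb C$, and $n_e$ is the first component of the symmetry mode in this sector, with eigenvalue $\mu_e$. The last term is absent if $\ell\ge2$. Subtracting a multiple of the symmetry mode from $\bn$ only changes $\beta$.

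\subsection{Positivity and the modes $\ell\ge2$}
For $\ell\ge1$ write
\[
h=-(D+2\ell+1)^{-1}(r^{2-\ell}n),\qquad f=r^\ell F\mathcal Y .
\]
Then $h$ is bounded, and $h=O(s)$ at the origin. Equation \eqref{feq} becomes
\begin{equation}\label{Feq}
(D+2\ell+1)(DF+h)=2\xi(D+\ell)F .
\end{equation}
Equivalently,
\begin{equation}\label{Seq}
-D(RF)=R(h+SF),\qquad SF:=(D+2\ell+1)^{-1}\big(2\xi(\eta+\ell+1)F\big).
\end{equation}
In terms of $h$, the operator $\cK$ is $h\mapsto-2AD(RF)$.

By \eqref{ids}, equation \eqref{Feq} has the explicit solution
\[
F=\theta,\qquad h=h_\ell:=\Gamma+3Q-3(D+2\ell+1)^{-1}w^2 .
\]
For $\ell=1$ this is the translation mode, with $h=\Gamma$. In that case there is also the solution $F=1$, $h=h_\circ:=(D+3)^{-1}(2\xi)$.

\begin{lemma}\label{L:pos}
The map $h\mapsto F$ preserves positivity, and hence so do $h\mapsto SF$ and $h\mapsto-2AD(RF)$. This holds on functions $h=O(h_\ell)$ if $\ell\ge2$, and on functions $h=O(h_\circ)$ if $\ell=1$.
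\end{lemma}

\begin{proof}
Let $Jk=R^{-1}\int_r^\infty Rk\dd r/r$. Then \eqref{Seq} reads $F=Jh+JSF$, and $J$ and $S$ are positive. For $\ell\ge2$, the function $h_\ell$ is positive and has a positive limit at infinity. Hence $Jh_\ell\ge c\theta$ and $JS\theta\le(1-c)\theta$. For $\ell=1$ we have $Jh_\circ\to\frac14$, so $JS1\le1-c$.

In both cases the Neumann series converges. Its sum gives a solution of \eqref{feq} with $Pf\in H^1$, and this solution is unique.
\end{proof}

Let $\ell\ge2$. Then \eqref{eig} reads $(D+\mu+\ell)(D+\mu+\ell+\frac32)h=-2AD(RF)$. If $|h|\le Ch_\ell$, then Lemma \ref{L:pos} and \eqref{ids} give
\[
|h|\le C(D+2)^{-1}(D+\tfrac72)^{-1}\Gamma_2=C\Gamma .
\]
The quotient $\Gamma/h_\ell$ is smaller than one on $[0,\infty)$ and tends to zero at infinity. Hence $h=0$.

\subsection{The modes $\ell=1$}
Subtract a multiple of the translation mode so that $h=O(s^2)$. Let $\nu(h)=F(0)$. By Lemma \ref{L:pos}, $\nu$ is a positive measure, and $\nu(\Gamma)=\nu(h_\circ)=1$. After normalizing $\beta$, equation \eqref{eig} reads
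\[
(D+\mu+1)(D+\mu+\tfrac52)h=2AR(h+SF)+\beta(2D+\mu+\tfrac92)(sg).
\]
Since $SF=\frac85\nu(h)s+O(s^2)$, the coefficient of $s$ gives $\beta=-\frac{16A}5\nu(h)/(\mu+\frac{17}2)$.

Let $F_0$ be the regular solution of \eqref{Feq} with $h=0$ and $F_0(0)=1$. Put $\fb=R\,SF_0=R(2\xi F_0-DF_0)$. Then $F=\nu(h)F_0-\Phi$, where
\[
(D+3)(D\Phi-h)=2\xi(D+1)\Phi,\qquad\Phi(0)=0 .
\]
If $h\ge0$, then $\Phi\ge0$, so $0\le R\,SF\le\nu(h)\fb$. Thus $\frac58R\,SF(r)=\int k(r,\cdot)h\dd\nu$ with a density $0\le k\le\frac58\fb(r)$. We arrive at
\begin{equation}\label{l1}
(D+\mu+1)(D+\mu+\tfrac52)h=2ARh+\frac{16A}5\int(k-k_\mu)h\dd\nu,\qquad k_\mu=\frac{\mu\,sg+\frac{17}2k_0}{\mu+\frac{17}2},
\end{equation}
where $k_0=\frac2{17}s(8j+\frac12g)\in[sj,sg]$.

For real $p,q$ and $\Re\mu\ge0$ we have $|p\mu+\frac{17}2q|\le\max(|p|,|q|)\,|\mu+\frac{17}2|$. Consequently,
\begin{equation}\label{kbd}
|k-k_\mu|\le\max\{sg,\tfrac54\fb-sj\}-k .
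\end{equation}
We test this bound on $h_\sharp=h_\circ-\frac25sg$. The corresponding solution of \eqref{Feq} is
\[
F_\sharp=1-c_A\theta,\qquad c_A=\frac{22-2A}{8A}.
\]
It satisfies $\frac{16A}5\nu(h_\sharp)=4A-8.8$ and $SF_\sharp=2\xi-h_\circ-c_A\Sigma$.

\begin{lemma}\label{L:one}
There are functions $M$ and $\bar h\in C^1$, with $\bar h\sim z^2$ on $(0,\infty)$, and a constant $\sigma<1$ such that
\begin{gather}
\max\{sg,\tfrac54\fb-sj\}\le M,\qquad\bar h\le h_\sharp,\label{one1}\\
2AR\bar h+(4A-8.8)M-2AR\,SF_\sharp\le\sigma(D+1)(D+\tfrac52)\bar h .\label{one2}
\end{gather}
\end{lemma}

The proof is in Appendix \ref{A:one}. Suppose that $|h|\le C\bar h$. By \eqref{kbd} and \eqref{one1}, the right side of \eqref{l1} is bounded by $C$ times the left side of \eqref{one2}. Hence $|h|\le\sigma C\bar h$. It follows that $h=0$ and $\beta=0$.

\subsection{The radial modes}
For $\ell=0$ put $G=-(D+1)^{-1}(sn)$, so that $G=O(s)$ at infinity. The symmetry mode is $G=DZ$, $f=\frac32-\xi$. Subtract a multiple of it so that $G=O(s^2)$ at the origin. Equations \eqref{feq} and \eqref{eig} become
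\begin{gather}
(D+1)(Df+G)=2\xi Df+\Omega s,\qquad\Omega=\langle2\xi G/s\rangle,\label{rad1}\\
(D+\mu)(D+\mu+\tfrac32)G=-2AD(Rf)+\beta(2D+\mu+3)DZ .\label{rad2}
\end{gather}
Define $\upsilon$, $f_1$ and $\Phi=\Phi[G]$ by
\[
(D+3-2\xi)\upsilon=1,\qquad f_1=D^{-1}(s\upsilon),\qquad(D+1)(D\Phi-G)=2\xi D\Phi,\quad\Phi(0)=0 .
\]
Then $f=c_0+\Omega(f_1+\frac16)-\Phi$ with $c_0=f(0)-\Omega/6$. Put $E_1=\frac A3(1-R(1+6f_1))$, which is $O(s^2)$.

We have $-2ADR=(2D+3)DZ$. So the coefficient of $s$ in \eqref{rad2} gives $7c_0+(\mu+7)\beta=0$. Since $(2-D)DZ=s\Gamma_1$, we obtain
\begin{equation}\label{l0}
(D+\mu)(D+\mu+\tfrac32)G=2AD(R\Phi)+\Omega\,DE_1-\frac{2\mu c_0}{\mu+7}\,s\Gamma_1 .
\end{equation}
We estimate the three terms on the right.

\step{The scalar coefficients.}
Let $p=sR/\int_0^\infty sR\dd r$, and define
\[
m=\int_r^\infty p,\qquad q=\frac mp,\qquad I_1=\int_0^r(1-m)q,\qquad I_2=\int_r^\infty mq,\qquad o=\int_0^r2\xi p=3(1-m)-rp .
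\]
Since $o(\infty)=3$, we have $|\Omega|\le3\sup|G|/s$.

Equation \eqref{rad1} gives $-Df=G+(r/p)\int_0^r(2\xi G/s-\Omega)p$. The condition $\langle f\rangle=0$ gives $f(0)=-\int mf'$. By Fubini's theorem,
\[
c_0=\int_0^\infty\frac Gs\,L'\dd r,\qquad L'=2\xi p\Big(\frac q{2w}+I_2-I_1-\frac16\Big),\qquad L=(3-o)I_1+o\Big(I_2-\frac16\Big).
\]
By Proposition \ref{P:prof}(a), $p$ is log-concave, so $q$ decreases. The derivative of the bracket in $L'$ is therefore at most $q(1-\eta)/(2\xi)-q<0$. Thus $L$ rises from $0$ to a single maximum and then falls to $-\frac12$. In Appendix \ref{A:zero} we prove that
\begin{equation}\label{Lmax}
\max L\le1.55 .
\end{equation}
Hence $|c_0|\le3.6\sup|G|/s$.

\step{The Volterra term and the term $DE_1$.}
We have
\[
D(R\Phi)=RG-R(D+1)^{-1}\big(2(1+\eta)\xi\Phi\big),
\]
and $G\mapsto\Phi[G]$ is positive. If $|G|\le\bar G$, it follows that
\[
|D(R\Phi)|\le D(2\Psi-R\bar\Phi),\qquad\text{where}\quad\Psi=D^{-1}(R\bar G),\quad\bar\Phi=\Phi[\bar G].
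\]
Comparison with $\xi\ge3z$ gives
\begin{equation}\label{ups}
\upsilon\ge\frac13+\frac{2s}{15}\quad\text{for all }s,\qquad\upsilon\ge\frac13+\frac{2s}{15}+\frac{s^2}{200}\quad\text{for }s\le4 .
\end{equation}
In particular, $1+6f_1\ge1+s+s^2/5$. Moreover $(1+\eta)\upsilon\ge1$, because $1+\eta\ge3-3z$ in the core and $1+\eta\ge\frac43$ in the tail. Now
\[
DE_1=4AR\xi\Big(f_1+\frac16-\frac\upsilon{2\theta}\Big),\qquad D\Big(f_1+\frac16-\frac\upsilon{2\theta}\Big)=\frac{(1+\eta)\upsilon-1}{2\theta}.
\]
The bracket vanishes at the origin, so $DE_1\ge0$.

\step{The frequency factor.}
Let $k=s\Gamma_1=D(s\Gamma)$ and $T_\mu=(D+\mu)^{-1}(D+\mu+\frac32)^{-1}$. Since $j$ decreases, $(4-D)k\ge0$. We use the identities
\begin{align*}
(\mu+4)T_\mu k&=(D+\mu+\tfrac32)^{-1}k+T_\mu(4-D)k,\\
(\mu+\tfrac{11}2)(D+\mu+\tfrac32)^{-1}k&=k+(D+\mu+\tfrac32)^{-1}(4-D)k .
\end{align*}
The right side of the second is bounded in modulus by $\frac{11}2(D+\frac32)^{-1}k$. For $\Re\mu\ge0$,
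\[
\frac{|\mu|}{|\mu+4||\mu+7|}\le\frac1{11},\qquad\frac{5.5|\mu|}{|\mu+4||\mu+5.5||\mu+7|}\le\frac1{14}.
\]
The second bound follows from $5929t\le(t+16)(t+30.25)(t+49)$ for $t\ge0$. Therefore
\[
\Big|\frac\mu{\mu+7}T_\mu k\Big|\le(D+\tfrac32)^{-1}\Big(\frac4{11}s\Gamma-\frac3{154}s\Gamma_1\Big).
\]

\step{Conclusion.}
Take $\bar G=2.8z^2(3+2z)$ in the core and $\bar G=s$ for $s>3$. Then $\bar G\le s$. If $|G|\le C\bar G$, the estimates above and \eqref{l0} give $|G|\le C(D+\frac32)^{-1}\mathfrak F$, where
\begin{equation}\label{frakF}
\mathfrak F=2A(2\Psi-R\bar\Phi)+3E_1+7.2\Big(\frac4{11}s\Gamma-\frac3{154}s\Gamma_1\Big).
\end{equation}
In Appendix \ref{A:zero} we prove that
\begin{equation}\label{zero}
(D+\tfrac32)^{-1}\mathfrak F\le\sigma\bar G\qquad\text{for some }\sigma<1 .
\end{equation}
Hence $G=0$ and $\beta=0$. This completes the proof of Theorem \ref{T:lin}.\qed

\section{Stable collapse}\label{S:nl}

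We prove Theorem \ref{T2}, which contains Theorem \ref{T1}. It suffices to obtain \eqref{concl} with $C\delta$ in place of $\delta$. We take $\delta_0=\delta^2$.

\subsection{Self-similar variables}
For $\alpha=(\alpha_0,\alpha')\in\R^4$ with $|\alpha|\le2\delta$, choose $T$ and $x_0$ in \eqref{ss} so that
\[
\lambda(0)=\lambda_0e^{\alpha_0},\qquad x_0=\lambda_0\alpha' .
\]
Put $\tau=-\log\lambda$, $\ve_1=b\lambda^{1/2}$, $\ve_2=\lambda^{1/2}/b$, $\partial=\partial_\tau+D+\frac32$ and $H=-\Delta+N$. System \eqref{PZ} becomes
\begin{equation}\label{sseq}
\begin{gathered}
\imu\partial U=\ve_1^{-1}HU+\ve_2\cE_\lambda U,\\
(\partial_\tau+D+2)N=N_1,\qquad(\partial_\tau+D+\tfrac72)N_1=\ve_2^2\Delta N+A\Delta|U|^2 .
\end{gathered}
\end{equation}
Here $\cE_\lambda$ is a symmetric first order operator whose coefficients are $O(\delta_0)$. We note that $\partial U_\flat=0$ and $[\partial,H]=-2H+N_1$.

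Let $\ve=C_\flat\lambda^{1/2}\ge\ve_1+\ve_2$, where $C_\flat$ is large in terms of $b$ and $u_\flat$. We choose $\lambda_0$ so small that $\ve\le\delta^2$. Since $\ve$ decays exponentially in $\tau$, also $\int\ve\dd\tau\lesssim\delta^2$.

Let $\bn=(\tilde n,\tilde n')=(N-N_*,N_1-N_*^1)$, and let $\mathbf p\in\R^4$ be the coordinates of $\Pi\bn$ in the basis $e_0,\dots,e_3$. Taylor expansion in $\alpha$ and \eqref{data} give, at $t=0$,
\begin{equation}\label{init}
\mathbf p=\alpha+O(\delta^2),\qquad\|\bn\|_{H^5\times H^4}\lesssim\delta .
\end{equation}

For $N$ close to $N_*$, let $e$ be the lowest eigenvalue of $H$. Let $\varphi>0$ be its eigenfunction with $\|\varphi\|_2=\|P\|_2$, and let $\sR$ be the inverse of $H-e$ on $\varphi^\perp$, extended by zero. The map $N\mapsto\varphi$ is smooth from $H^4$ to $H^6$. Moreover, $\sR:H^m\to H^{m+2}$ is bounded for $0\le m\le4$, and $\partial\varphi=-\sR(N_1\varphi)$. We define
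\[
\psi=\varphi+\imu\ve_1\sR\partial\varphi,\qquad\partial_\tau\gamma=-e/\ve_1,\quad\gamma|_{t=0}=0,\qquad\Upsilon=U-U_\flat-e^{\imu\gamma}\psi .
\]
The ground state transforms like $U$ under a change of $\alpha$. Hence $\|\Upsilon\|_{H^6}\lesssim\delta^2$ at $t=0$, for every $\alpha$.

\subsection{The bootstrap}
\begin{proposition}\label{P:boot}
There is an absolute constant $K$ such that the following holds for small $\delta$. As long as the solution exists, $t<T$ and $|\mathbf p|\le3\delta$, we have
\begin{equation}\label{boot}
\|\bn\|_{\cH^4}+\ve_2\|\nabla\tilde n\|_{H^4}\le K\delta,\qquad\|\Upsilon\|_{H^6}\le\delta,
\end{equation}
and
\begin{equation}\label{ode}
\partial_\tau\mathbf p=\operatorname{diag}(\tfrac32,1,1,1)\,\mathbf p+O(K^2\delta^2).
\end{equation}
\end{proposition}

\begin{proof}
We assume \eqref{boot} and improve it. For $K\delta$ small, the constants below do not depend on $K$.

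\step{The Schr\"odinger component.}
The corrector in $\psi$ cancels $\imu\partial\varphi$. Thus $\Upsilon+U_\flat$ solves the first equation of \eqref{sseq} with the additional source $e^{\imu\gamma}F$, where
\[
F=\partial(\ve_1\sR\partial\varphi)+\ve_2\cE_\lambda\psi,\qquad\sR\partial\varphi=-\sR^2(N_1\varphi).
\]
By \eqref{sseq}, $(\partial_\tau+D)N_1$ is bounded in $H^2$. The operator $\sR^2$ gains four derivatives, and $[\partial,\sR]$ has the mapping properties of $\sR$. So the first term of $F$ is $O(\ve)$ in $H^6$. Since $\|\psi\|_{H^7}\lesssim1+\|N\|_{H^5}$ and $\ve_2\|N\|_{H^5}\lesssim1$, we obtain
\[
\|F\|_{L^2}\lesssim\ve,\qquad\|F\|_{H^6}\lesssim\delta^2 .
\]
Also $\|U_\flat\|_{W^{6,\infty}}+\|\nabla U_\flat\|_{H^7}=O_\flat(\lambda)$ and $\|(\ve_1^{-1}H+\ve_2\cE_\lambda)U_\flat\|_{L^2}\le\ve$. The operator $\partial-\partial_\tau$ is skew-symmetric. Hence $\frac{\mathrm d}{\mathrm d\tau}\|\Upsilon\|_2\lesssim\ve$, which gives $\|\Upsilon\|_2\lesssim\delta^2$.

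Next apply $H^3$, the third power of $H$, to the equation for $\Upsilon+U_\flat$. We have
\[
[\partial,H^3]=-6H^3+H^2N_1+HN_1H+N_1H^2 .
\]
The last three terms are bounded from the Sobolev space of order four to $L^2$. The operator $\ve_2[H^3,\cE_\lambda]$ has order six, and its norm is $O(\delta_0\ve_2(1+\|N\|_{H^5}))=O(\delta^2)$. The contributions of $U_\flat$ are $O(\ve)$. With $\mathcal N=\|H^3(\Upsilon+U_\flat)\|_2$ we get
\[
\partial_\tau\mathcal N\le-6\mathcal N+C\|\Upsilon\|_{H^4}+C\delta^2 .
\]
Now $\|\Upsilon\|_{H^6}\lesssim\mathcal N+\|\Upsilon\|_2+\ve$. By interpolation, $C\|\Upsilon\|_{H^4}\le\mathcal N+C'\delta^2$. It follows that $\|\Upsilon\|_{H^6}\lesssim\delta^2$.

\step{The wave component.}
We have $\partial_\tau\bn=\cL\bn+(0,\ve_2^2\Delta\tilde n+\mathcal G)$, where
\[
\mathcal G=\ve_2^2\Delta N_*+A\Delta(|U|^2-\varphi^2)+\big(A\Delta(\varphi^2-R)-\cK\tilde n\big).
\]
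The last bracket is quadratic in $\tilde n$, so $\|\mathcal G\|_{H^4}\lesssim K^2\delta^2$. One derivative lower, the sound term is small as well: $\|\ve_2^2\Delta\tilde n\|_{H^3}\lesssim\ve_2K\delta$. Projecting with $\Pi$ gives \eqref{ode}. Duhamel's formula, Theorem \ref{T:lin} and \eqref{init} give
\[
\|\bn\|_{\cH^3}\lesssim\delta+K^2\delta^2 .
\]
At top order we put the sound term into the energy
\[
\mathcal M=2A\|\nabla^4\tilde n\|_2^2+\|\nabla^4\tilde n'\|_2^2+\ve_2^2\|\nabla^5\tilde n\|_2^2 .
\]
Its contributions to $\partial_\tau\mathcal M$ cancel after an integration by parts, and $\ve_2$ decreases. The dissipation from Section \ref{S:lin} and the bound $\cK':H^3\to H^4$ yield
\[
\partial_\tau\mathcal M\le-\mathcal M+C\|\bn\|_{\cH^3}^2+C\|\mathcal G\|_{H^4}^2 .
\]
So the first quantity in \eqref{boot} is at most $C(\delta+K^2\delta^2)$. We choose $K=4C$ and then $\delta$ small.
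\end{proof}

\subsection{Choice of the blow-up time and point}
Suppose that for every $|\alpha|\le2\delta$ there is a first time at which $|\mathbf p|\ge\delta$, before $T$ and before the maximal existence time. By \eqref{ode}, $|\mathbf p|$ is strictly increasing while $\delta\le|\mathbf p|\le3\delta$. Hence this first time is continuous in $\alpha$.

The value of $\mathbf p/|\mathbf p|$ at that time defines a continuous map from the ball to the sphere. By \eqref{init}, it is close to $\alpha/|\alpha|$ on the boundary. This contradicts Brouwer's theorem.

So \eqref{boot} holds throughout for some $\alpha$. By Lemma \ref{L:lwp}, the solution exists on $[0,T)$, and $T=\frac2{3b}\lambda(0)^{3/2}\le\lambda_0^{3/2}/b$. Since $\|\psi-P\|_{H^6}\lesssim K\delta$, we obtain \eqref{concl}. It implies \eqref{rates}, so $T$ is the maximal existence time.\qed

\section{Collapse caused by noise}\label{S:noise}

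The coefficients \eqref{coef} are almost surely continuous and vanish at $t=0$. So the hypothesis of Theorem \ref{T2} holds with probability tending to one as $\lambda_0\to0$. The rates \eqref{rates} pass from $(u,n)$ to $(X,\Re Y)$, because $B_1$ and $\mathcal T$ are smooth in space and locally bounded in time. This proves Theorem \ref{T3}(i).

For part (ii) we steer the solution into the set \eqref{data}. After a translation and a constant phase rotation, we may assume that $X_0(0)>0$.

\begin{lemma}\label{L:ctrl}
There are $b,u_\flat,\lambda_0$ as in Theorem \ref{T1} with $\lambda_0^{3/2}/b<t_*/2$, a time $t_1<t_*/2$, and real paths $B_1,B_2\in C^\infty([0,t_1];H^\infty)$ vanishing at $t=0$, with the following property. The solution of \eqref{SZ} driven by these paths exists on $[0,t_1]$ and satisfies \eqref{data} at time $t_1$.
\end{lemma}

\begin{proof}
\step{The target.}
Let $r_1$ be small, and write $X_0=|X_0|e^{\imu S_0}$ on $\{|x|\le2r_1\}$, with $S_0(0)=0$. Fix a radial cutoff $0\le\chi_0\le1$ supported in the unit ball and equal to one near the origin. Put $\chi=\chi_0(\cdot/r_1)$ and
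\[
\varrho^{1/2}=1-\tfrac12\chi+\beta\lambda_0^{-3/2}P(\cdot/\lambda_0)\chi,\qquad\Theta(x)=\Big(3\int_0^{|x|}\varrho\,r^2\dd r\Big)^{1/3}\frac x{|x|}.
\]
We choose $\beta>0$ so that $\int(\varrho-1)=0$. Then $\beta\to\beta_0=cr_1^{3/2}$ as $\lambda_0\to0$. The map $\Theta$ is a radial diffeomorphism with Jacobian $\varrho$, and it is the identity for $|x|\ge r_1$. Let
\[
X_\sharp=e^{\imu S_0}\varrho^{1/2}\,|X_0|\circ\Theta\quad\text{for }|x|\le r_1,\qquad X_\sharp=X_0\quad\text{for }|x|>r_1 .
\]

As $\lambda_0\to0$, the map $y\mapsto\Theta(\lambda_0y)$ converges to
\[
\beta_0^{2/3}\Big(3\int_0^{|y|}P^2r^2\dd r\Big)^{1/3}\frac y{|y|}.
\]
This limit and its derivatives are $O(r_1)$. For fixed $r_1$, the derivatives of $\Theta(\lambda_0y)$ of order $k$ are $O(\langle y\rangle^{-k})$ on $|y|\le r_1/\lambda_0$, uniformly in $\lambda_0$.

Set $b\sqrt A=\beta_0X_0(0)$. By dominated convergence, the rescaling of the part of $X_\sharp$ that contains $P$ tends to $P+O(r_1)$ in $H^6$. The other part converges in $L^2$, before rescaling, to some function $u_\infty$. After rescaling, its sixth derivatives tend to zero in $L^2$.

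We choose first $r_1$ small, then $u_\flat\in H^8$ close to $u_\infty$ in $L^2$, and then $\lambda_0$ small. With these choices $X_\sharp$ makes the first term of \eqref{data} smaller than $\delta_0/2$.

\step{The Schr\"odinger component.}
The maps $(1-\sigma)\,\mathrm{id}+\sigma\Theta^{-1}$, $0\le\sigma\le1$, are radial diffeomorphisms. They are therefore generated by gradient fields $2\nabla S_\sigma$, with smooth $S_\sigma$ supported in $\{|x|\le r_1\}$. Let $\sigma(t)=\sigma_0(t/t_1)$, where $\sigma_0$ increases smoothly from $0$ to $1$ and is constant near the endpoints.

For small $t_1$, write $e^{\imu t\Delta}X_0=\tilde m^{1/2}e^{\imu\tilde S}$ on $[0,t_1]\times\{|x|\le2r_1\}$. Put $S=\tilde S+\sigma'S_{\sigma(t)}$, and solve
\[
\partial_tm+2\operatorname{div}(m\nabla S)=0,\qquad m(0)=|X_0|^2 .
\]
For small $t_1$, the characteristics that meet $\{|x|\le r_1\}$ stay inside $\{|x|<\frac32r_1\}$. So we may take $m=\tilde m$ outside that ball.

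Then $X=m^{1/2}e^{\imu S}$, extended by $e^{\imu t\Delta}X_0$, solves $\imu\partial_tX+\Delta X=V_1X$ with a smooth, real, compactly supported potential $V_1$. As $t_1\to0$, the flow at time $t_1$ tends smoothly to $\Theta^{-1}$. Hence $X(t_1)\to X_\sharp$ in $H^6$. We fix $t_1$ small.

\step{The wave component.}
Choose a real $n\in C^\infty([0,t_1];H^\infty)$ with $n(0)=\Re Y_0$ and $n(t_1)=\lambda_0^{-2}N_*(\cdot/\lambda_0)$. Set
\[
Y=n+\imu\Im Y_0+\imu|\nabla|\int_0^t(n+|X|^2)\dd t' .
\]
The integral $\int_0^{t_1}n\dd t$ is still arbitrary, and $\Delta H^\infty$ is dense in $H^4$. So we can bring $-|\nabla|\Im Y(t_1)$ arbitrarily close to $b\lambda_0^{-7/2}N_*^1(\cdot/\lambda_0)$ in $H^4$. Then $(X,Y)$ solves \eqref{SZ} with $\partial_tB_1=n-V_1$ and $\partial_tB_2=\partial_tn+|\nabla|\Im Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(ii)]
By non-degeneracy, the law of $(B_1,B_2)$ has full support among continuous $H^m\times H^m$-valued paths starting at zero, for every $m$. Condition \eqref{data} is open. By Lemmas \ref{L:lwp} and \ref{L:ctrl}, with positive probability the solution exists on $[0,t_1]$ and satisfies \eqref{data} at time $t_1$.

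The increments of the noise after $t_1$ are independent of this event. With positive probability they satisfy the smallness hypothesis of Theorem \ref{T2}. We restart the rescaling transform at $t_1$ and apply that theorem. The solution collapses no later than $t_1+\lambda_0^{3/2}/b<t_*$.
\end{proof}

\appendix
\section{The barrier for $\ell=1$}\label{A:one}

We prove Lemma \ref{L:one}. Define
\[
g_+=(1-z)^2\Big(1-\frac z3+\frac{z^2}{10}\Big),\qquad j_-=(1-z)^4\Big(1-\frac z2\Big).
\]
We take
\[
(M,\bar h)=(sg_+,\ 1.75z^2)\ \text{ in the core},\qquad(M,\bar h)=\Big(0.644,\ 2.4-\frac{2.50625}\rho+\frac{0.54375}{\rho^3}\Big)\ \text{ for }s>3 .
\]
The two pieces of $\bar h$ match to first order.

\subsection{The core}
Throughout this subsection, $0\le z\le\frac12$. Applying $D+5$ and using $\theta\le\theta_+$, we find
\begin{equation}\label{Qbd}
Q/s\le0.2-0.257z+0.078z^2,\qquad h_\circ/s\le0.4-0.257z .
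\end{equation}
Since $\theta$ decreases, $Q\ge w^2/5$. Hence
\[
(1-z)^2\le\frac{5\Sigma}{8s}\le t_+:=1-1.606z+0.903z^2-0.21z^3 .
\]

\step{Bounds for $g$ and $j$.}
As $g_+\le t_+$, the worst case for a supersolution of \eqref{geq} is $A=17/4$. We compute
\[
(D+4)(D+\tfrac{11}2)g_+-(1-z)^3(8.5g_++13.5t_+)\ge z(1-z)^3(2.5-3.61z-0.64z^2-0.85z^3)\ge0 .
\]
So $g\le g_+$.

For the lower bound, insert $g\ge j$ in \eqref{geq}. The worst case is $A=22/5$. By Proposition \ref{P:prof}(c),
\[
R\big(2.2j_-+3.3(1-z)^2\big)-(D+\tfrac{11}2)j_-\ge z(1-z)^4(0.75-0.33z-1.05z^2)\ge0 .
\]
So
\begin{equation}\label{jlow}
j\ge j_-\qquad\text{in the core}.
\end{equation}

\step{The bound for $\fb$.}
The equation for $F_0$ is $D(D+3)F_0=2\xi(D+1)F_0$. Since $\xi\ge3z$, the function $F_-=1+\frac s5+\frac{2s^2}{105}$ is a subsolution. The function $F_+=1+\frac s5+\frac{s^2}{45}+\frac{2s^3}{675}$ is a supersolution, because
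\[
\frac{(1-z)^3}{2s}\big(D(D+3)F_+-2s\theta_+(D+1)F_+\big)\ge z(0.033+0.173z-0.547z^2+0.244z^3-0.072z^4)\ge0 .
\]
Comparison bounds both $F_0$ and $DF_0$. Therefore $\fb\le(1-z)^3(2s\theta_+F_+-DF_-)$, and
\[
g_++j_--\frac{5\fb}{4s}\ge z(0.2-0.205z-0.748z^2+0.93z^3-0.24z^4)\ge0 .
\]
This proves the first part of \eqref{one1}. At $s=3$ the same bounds give
\begin{equation}\label{at3}
sg\le0.644,\qquad sj\ge0.14,\qquad RF_0\le0.235,\qquad RF_0\le\fb\le0.611 .
\end{equation}

\step{The main inequality.}
From $\xi\ge3z$ we get $h_\circ\ge\frac65z+\frac{12}{35}z^2+\frac{16}{105}z^3$. Hence
\[
h_\sharp\ge z^2(1.94-0.37z+0.12z^2)\ge\bar h .
\]
By \eqref{Qbd} and $1-z\le\theta\le1$,
\[
SF_\sharp/s\ge1.6-1.743z-c_A(1.6-2.771z+1.234z^2)>0 .
\]
Insert this bound and $R_-\le R\le(1-z)^3$ in the left side of \eqref{one2}. The result increases with $A$, because $g_+\ge(1-z)^3$. For $A=22/5$, the lower bound for $2A\,SF_\sharp/s$ is at least $8.8-6.2z-4.1z^2$. It remains to compute
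\begin{multline*}
(D+1)(D+\tfrac52)\bar h-8.8(1-z)^3\bar h-s\big(8.8g_+-R_-(8.8-6.2z-4.1z^2)\big)\\
\ge\frac{3z^2}{1-z}\big[(1.75-5.9z+5.66z^2)+z^3(1.44-2.36z-0.74z^2)\big].
\end{multline*}
The first quadratic has negative discriminant, and the second is positive on $[0,\frac12]$. This proves \eqref{one2} in the core.

\subsection{The tail}
By Proposition \ref{P:prof}(d), $(D+\frac72)(sg)\le2.08$. Together with \eqref{at3} this gives $sg\le0.644$. Since $(D+\frac72)\Gamma_1\ge0$, we also have $sj\ge0.14\rho^{-7/2}$.

Put $G_0=RF_0$. Then
\[
DG_0=-\fb,\qquad(D+3+2\xi)\fb=2(\eta+2)\xi G_0 .
\]
As $\xi\ge\frac32$ and $\eta>0$, it follows that $(D+3+2\xi)(\fb-G_0)\ge0$. So $\fb\ge G_0$ and $G_0\le0.235/\rho$. Using $\eta<2$ and $\xi\le1.8\rho^2$, we obtain
\[
(D+3+2\xi)(0.515+0.1\rho^{-4})\ge\xi(1.03+0.858\rho^{-2})\ge1.88\,\xi/\rho\ge2(\eta+2)\xi G_0 .
\]
Thus $\fb\le0.515+0.1\rho^{-4}$, and $\frac54\fb-sj\le0.644$.

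At $\rho=1$ we have $\bar h+0.2576\le0.7\le h_\circ$. By Proposition \ref{P:prof}(d) and the inequality between arithmetic and geometric means,
\[
(D+3)(\bar h+0.2576)=7.9728-\frac{5.0125}\rho\le2.771\rho+1.8-\frac{1.502}\rho\le2\xi .
\]
Hence $\bar h\le h_\circ-0.2576\le h_\sharp$. This completes the proof of \eqref{one1}. It also shows that $SF_\sharp\ge0$, by Lemma \ref{L:pos}.

Finally, $\bar h\le0.4375+0.963(\rho-1)$ and $2AR\le1.1\rho^{-3}$. Therefore
\[
(D+1)(D+\tfrac52)\bar h-8.8M-2AR\bar h\ge\rho^{-3}\big(0.33\rho^3+0.06-1.06(\rho-1)\big).
\]
The right side has a positive lower bound on $\rho\ge1$. This proves \eqref{one2}.\qed

\section{The barrier for $\ell=0$}\label{A:zero}

\subsection{Proof of \eqref{Lmax}}
Let $\alpha=r/q$ and $\Lambda=\alpha+1/\upsilon$. Since $\upsilon=(1-m)/(rp)$, we have
\begin{gather*}
m=\frac1{1+\alpha\upsilon},\qquad3-o=\frac{3+\alpha}{1+\alpha\upsilon},\qquad I_1'=\frac r\Lambda,\\
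D\alpha=\alpha(\alpha+3-2\xi),\qquad D\Lambda=\Lambda(3-2\xi+2\alpha-\Lambda).
\end{gather*}
Because $q$ decreases, $\alpha$ increases, $\alpha\ge2\xi-2$ and $I_2\le mq^2$. Because $3\upsilon\ge1$, the expression for $3-o$ decreases in both $\alpha$ and $\upsilon$.

\step{A lower bound for $\alpha$.}
We claim that $\alpha\ge\alpha_-:=1.7r-1.25$ for $r\le5$. At $r=5$ we have $\alpha\ge2\xi-2\ge7.28>\alpha_-$. At a last crossing point, the equation for $\alpha$ would give
\[
2\xi\le\alpha_-+2-1.25/\alpha_- .
\]
In the core, $6z$ exceeds the right side: the difference decreases in $r$ and is larger than $0.04$ at $r=\sqrt3$. For $\sqrt3\le r\le5$, Proposition \ref{P:prof}(d) excludes a crossing, because
\[
-0.17r^3+1.91r^2-4.4825r+3.25>0
\]
on that interval. This proves the claim.

\step{An upper bound for $I_1$.}
In the core, $\xi\le3z+1.2z^2$. The function $1/(3-3.9z)$ is then a supersolution for $\upsilon$, since $1.5-6.81z+9.36z^2>0$. Using $z\le s/3$ and $z\le r/(2\sqrt3)$, we obtain
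\[
\Lambda\ge3-1.3s\quad(r\le\tfrac34),\qquad\Lambda\ge1.75+0.574r\quad(\tfrac34\le r\le\sqrt3).
\]
In the tail, $D\Lambda\ge\Lambda(1+\alpha-\Lambda)$ and $\alpha\ge1.69$. So $\Lambda\ge2.69$ there.

Thus $(1/\Lambda-0.372)_+$ vanishes for $s\le0.239$ and for $r\ge1.635$. It is at most $0.069$ for $r\le\frac34$. By convexity it is at most $0.0866(1.635-r)/0.885$ on $[\frac34,1.635]$. Integration gives
\[
I_1\le0.186s+0.052\qquad\text{for all }r .
\]

\step{The maximum.}
At the point $r_0$ where $L'=0$, we have
\[
L=3I_1-\frac{o\,q}{2w}=3\Big(I_2-\frac16\Big)+\frac{(3-o)q}{2w}.
\]
If $r_0\le1.58$, the first formula gives $L\le1.55$.

If $r_0\ge2$, we use the second formula and $w\ge0.8$. The functions $I_2$, $3-o$ and $q$ decrease. At $r=2$, the bound $\alpha\ge2.15$ and \eqref{ups} give $I_2\le0.286$, $3-o\le1.7$ and $q\le0.931$. Hence $L\le1.35$.

It remains to consider $r_0=1.58+t$ with $0\le t\le0.42$. Then $\alpha\ge1.436+1.7t$, and \eqref{ups} gives
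\[
1+\alpha\upsilon\ge\mathsf n:=2+1.9t+1.14t^2 .
\]
By convexity, $q^2\le1.211-0.82t$. Hence $I_2-\frac16\le\mathsf j:=0.44-0.96t+0.5t^2$, because
\[
(\mathsf j+\tfrac16)\mathsf n-(1.211-0.82t)\ge t(0.0525-0.1325t-0.145t^2+0.57t^3)\ge0 .
\]
Therefore
\[
L\le3\mathsf j+(4.436+1.7t)(0.0764+1.548t-0.314t^2)/\mathsf n,
\]
and we obtain
\[
\mathsf n(1.55-L)\ge(0.121-0.8t+1.495t^2)+t^3(0.967-1.71t)>0 .
\]
Here the quadratic has negative discriminant. This proves \eqref{Lmax}.\qed

\subsection{Proof of \eqref{zero}}
The first two terms of \eqref{frakF} are nonnegative and proportional to $A$. Their sum is therefore at most
\[
4.4\big[4\Psi+1-R(2\bar\Phi+1+s+s^2/5)\big].
\]

\step{The core.}
From $R\le(1-z)^3$ we get
\[
\Psi\le2.1z^2-\tfrac{28}{15}z^3-0.35z^4+0.56z^5 .
\]
Let $\Phi_-=z^2(2.1-0.7z-0.7z^2)/(1-z)^2$. Then
\[
D\Phi_-=8.4z^2+12.6z^3+1.4\sum_{k\ge4}(2k+1)z^k .
\]
The inequality $(D+1)(D\Phi_--\bar G)\le6z\,D\Phi_-$ holds coefficient by coefficient. So $D\bar\Phi\ge D\Phi_-$ and $\bar\Phi\ge\Phi_-$.

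By \eqref{jlow}, $s\Gamma_1\ge36z^2(1-z)^2(1-z/2)$. We insert these bounds together with Proposition \ref{P:prof}(c) and find
\[
(D+\tfrac32)\bar G-\mathfrak F\ge z^2(0.59+13.5z-21.5z^2-11.3z^3)\ge0.5z^2 .
\]
This proves \eqref{zero} in the core. It also gives $(D+\frac32)^{-1}\mathfrak F<2.8$ at $s=3$.

\step{The tail.}
Put $t=s-3$. At $s=3$ the core bounds give
\[
\Psi\le0.2873,\qquad\bar\Phi\ge1.575,\qquad D\bar\Phi-\bar G\ge2.8,\qquad\Gamma\le0.663 .
\]
By Proposition \ref{P:prof}(d), the bound on $\Gamma$ persists in the tail.

The function $D\bar\Phi-\bar G$ is continuous. Since $2\xi\ge3$, its quotient by $s$ increases. Thus $\partial_s\bar\Phi\ge\frac{29}{30}$, and
\[
R(2\bar\Phi+1+s+s^2/5)\ge0.105\cdot8.95\,(1+0.46t)e^{-0.6t}\ge0.105\cdot8.95\,(1-0.23t).
\]
Also $\Psi\le0.2873+\frac34\big(\frac14-\frac9{(6+t)^2}\big)$. Dropping the negative term with $\Gamma_1$ in \eqref{frakF}, we obtain
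\[
\mathfrak F-3.5s\le0.04-0.81t+3.3\Big(1-\frac{36}{(6+t)^2}\Big).
\]
The right side is concave. It is smaller than $0.13$ everywhere and negative for $t\ge2$. Hence
\[
\mathfrak F<3.5s+\frac{4.5}{s^2}=(D+\tfrac32)\Big(s-\frac{1.8}{s^2}\Big),\qquad\limsup_{s\to\infty}\frac{\mathfrak F}s\le2.69 .
\]
The function $s-1.8/s^2$ equals $2.8$ at $s=3$. Comparison now proves \eqref{zero} in the tail.\qed

\end{document}
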